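\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\en}{\operatorname{en}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Occurrence of representations of rank one $p$-adic groups on compact quotients}
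\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tablecontents

Let $G$ be a semi-simple group of rank one over a non-archimedean local field. We prove that an irreducible smooth complex representation of $G$ occurs in $L^2(\Gamma\backslash G)$ for some discrete cocompact subgroup $\Gamma$ if and only if it is defined over a number field, is integral at every finite place, and is unitary at every infinite place. The group $\Gamma$ can be found inside any discrete cocompact subgroup given in advance.

\section{Introduction}

We fix a non-archimedean local field $F$, of any characteristic, whose residue field has $q$ elements and characteristic $p$. We fix a connected semi-simple $F$-group $\mathbf G$ of $F$-rank $1$ and put $G=\mathbf G(F)$. For a discrete cocompact subgroup $\Gamma$ of $G$ and a ring $A$, let $C^\infty(\Gamma\backslash G,A)$ be the module of locally constant functions $\Gamma\backslash G\to A$. The multiplicity of an irreducible smooth complex representation $\pi$ of $G$ is
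$$m(\pi,\Gamma)=\dim\Hom_G(\pi,C^\infty(\Gamma\backslash G,\CC)).$$
We say that $\pi$ \emph{occurs} if $m(\pi,\Gamma)\neq0$ for some $\Gamma$. The inverse spectral problem for $G$ asks which representations occur.

\medskip
The following is known.

-- The square integrable representations occur. This comes from the limit multiplicity formula of DeGeorge and Wallach \cite{DW}, in its $p$-adic form. Vign\'eras used it to find integral structures with admissible reduction modulo $p$ \cite{V2}, \cite{HKV}.

-- Every unitary representation is a limit, for the Fell topology, of representations which occur. This follows by induction from the theorem of Lubotzky and Shalom that the representations with finite image are dense in the unitary dual of a free group \cite{LS}. For the limit points of eigenvalues of regular graphs, see Alon and Wei \cite{AW}.

-- Every totally real algebraic integer is an eigenvalue of a finite tree \cite{Sal}. In that statement the valency is not prescribed, whereas here it is fixed by $G$.

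None of these results decides whether a given principal series occurs.

\medskip
A \emph{model} of $\pi$ over a number field $E\subset\CC$ is an $E$-representation $V$ of $G$ with $\CC\otimes_EV\simeq\pi$. It is \emph{integral} at a finite place $v$ of $E$ if $E_v\otimes_EV$ has a $G$-invariant ultrametric norm. It is \emph{unitary} at an infinite place $v$ if $E_v\otimes_EV$ has a $G$-invariant positive definite hermitian form.

\begin{theorem}\label{thm main}
For an irreducible smooth complex representation $\pi$ of $G$, the following properties are equivalent.

{\rm a)} $\pi$ occurs.

{\rm b)} $\pi$ has a model over a number field which is integral at all finite places and unitary at all infinite places.

{\rm c)} Every discrete cocompact subgroup of $G$ contains a subgroup $\Gamma$ of finite index with $m(\pi,\Gamma)\neq0$.
\end{theorem}

In particular, the set of representations carried by the finite coverings of $\Gamma\backslash G$ is the same for all $\Gamma$, arithmetic or not.

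For $G=PGL(2,F)$ the answer is explicit, and it has the shape of the Honda--Tate theorem. Let $\varpi$ be a uniformizer of $F$. For a smooth character $\chi$ of $F^*$, let $I(\chi)$ be the normalized induction of $\chi\otimes\chi^{-1}$, and put $\alpha=q^{1/2}\chi(\varpi)$.

\begin{corollary}\label{cor PGL2}
The irreducible representations of $PGL(2,F)$ which occur are:

{\rm (i)} the characters, the twists of the Steinberg representation and the supercuspidal representations;

{\rm (ii)} the $I(\chi)$ with $\chi^2$ ramified, such that $\alpha$ is an algebraic integer all of whose conjugates have absolute value $q^{1/2}$;

{\rm (iii)} the $I(\chi)$ with $\chi^2$ unramified, such that $\alpha+q/\alpha$ is an algebraic integer all of whose conjugates lie in the open real interval $(-q-1,q+1)$.
\end{corollary}

Along a decreasing sequence of normal subgroups with trivial intersection, only the square integrable representations have a multiplicity growing like the covolume \cite{DW}, \cite{Sau}. Along other sequences, every infinite dimensional representation which occurs does so.

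\begin{theorem}\label{thm mult}
Assume that $\pi$ is infinite dimensional and occurs. Every discrete cocompact subgroup of $G$ contains a subgroup $\Gamma_1$ of finite index, with a surjective homomorphism $\kappa:\Gamma_1\to\Z$, such that
$$\inf_{k\geq1}\ k^{-1}\,m(\pi,\kappa^{-1}(k\Z))>0.$$
\end{theorem}

We now describe the proof of Thm.~\ref{thm main}. The implication a)~$\Rightarrow$~b) is the classical one: the norms are the $L^2$-norm and the supremum norms on $\Gamma\backslash G$ (compare \cite[\S6]{V2}). The work lies in b)~$\Rightarrow$~c). A discrete cocompact subgroup of $G$ contains a free group $\Phi$ of finite index, and a model of $\pi$ is a finitely presented $\Q[\Phi]$-module. Call a linear form on a $\Q[\Phi]$-module \emph{periodic} if its $\Phi$-orbit is finite. We need a non-zero periodic form.

\begin{proposition}\label{prop periodic}{\rm [Periodic linear forms]}
Let $\Phi$ be a free group of finite rank and $M$ a finitely presented $\Q[\Phi]$-module. Assume that $\R\otimes M$ has a $\Phi$-invariant positive definite quadratic form, and that $\Q_\ell\otimes M$ has a $\Phi$-invariant ultrametric norm for every prime number $\ell$. Then every linear form on a finite dimensional subspace of $M$ extends to a periodic linear form $M\to\Q$.
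\end{proposition}

When $\Phi=\Z$ acts on a number field by multiplication, this is Kronecker's characterization of the roots of unity.

A periodic form is obtained from a finitely supported positive measure on a Euclidean lattice whose images under certain pairs of orthogonal projections coincide. We call such a measure balanced. A very wide Gaussian is balanced up to an exponentially small error, and the difficulty is to remove the error without losing positivity or finite support. One wants to push the error into a fixed finite set. This cannot be done by contraction alone, because the projections may be isometric in some directions. We cut the lattice by rational hyperplanes nearly tangent to a large sphere. These slices form a problem of the same kind in smaller dimension, and every projection which leaves a slice is strictly contracting on it. An induction on the dimension then gives the key result, Prop.~\ref{prop key}.

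\medskip
The closest earlier work is that of Ellenberg and Hardt \cite{EH} on a conjecture of Smyth \cite{Smy}. They prove a local-global principle for one linear equation over $\Q$ in identically distributed random variables. The formulation by balanced measures, and the plan of discretizing a real solution and then correcting it, are found in \cite{Smy} and \cite{EH}. The passage from balanced weights to finite actions of a free group is standard; see Bowen \cite{Bow}. A related question of extension to finite groups of isometries appears in \cite{MM}. The description of integral structures by compatible lattices along a tree is due to Vign\'eras \cite{V1}.

Our argument uses that $\Phi$ is free. It says nothing about groups of higher rank, and it does not produce congruence subgroups.

\section{Graphs of Euclidean lattices}\label{S graphs}

A \emph{Euclidean space} will mean a finite dimensional $\Q$-vector space $V$ with a positive definite symmetric bilinear form $\langle\ ,\ \rangle:V\times V\to\Q$. We write $|x|^2=\langle x,x\rangle$. An \emph{affine lattice} in $V$ is a coset $\Lambda\subset V$ of a $\Z$-lattice $L$ of full rank. We put $L^\vee=\{m\in V\ |\ \langle m,L\rangle\subset\Z\}$.

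A \emph{projection} $(V,\Lambda)\to(V',\Lambda')$ is a linear map $f:V\to V'$ such that $f(\Lambda)=\Lambda'$ and the adjoint $f^*:V'\to V$ is isometric. Then $ff^*=1$ and $f(L)=L'$, so that
\begin{equation}\label{eq proj}
|fx|^2=|x|^2-\dist(x,f^*V')^2,\qquad f^*(L'^\vee)=L^\vee\cap f^*V'.
\end{equation}

\begin{definition}
A \emph{system} $\mathcal S$ consists of:

-- a finite oriented graph, with set of vertices $\mathcal A$ and set of edges $\mathcal E$ (loops and multiple edges are allowed, and the graph may be disconnected or empty);

-- for each $z\in\mathcal A\sqcup\mathcal E$, a Euclidean space $V_z$ and an affine lattice $\Lambda_z\subset V_z$, coset of a lattice $L_z$;

-- for each edge $e$ from $a$ to $b$, projections $s_e:(V_a,\Lambda_a)\to(V_e,\Lambda_e)$ and $t_e:(V_b,\Lambda_b)\to(V_e,\Lambda_e)$.

We say that $\mathcal S$ has dimension $\leq n$ if $\dim V_a\leq n$ for all $a\in\mathcal A$.
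\end{definition}

We call $s_e$ an \emph{arrow at $a$} of sign $+$, and $t_e$ an \emph{arrow at $b$} of sign $-$. A loop gives two arrows at the same vertex. Put
$$X=\bigsqcup_{a\in\mathcal A}\Lambda_a,\qquad Y=\bigsqcup_{e\in\mathcal E}\Lambda_e.$$
Let $\R[X]$ and $\R[Y]$ be the spaces of finitely supported real measures on these sets, and let $[x]$ be the Dirac measure at $x$. For a measure $\mu$, let $\|\mu\|=\sum_x|\mu(x)|$. Its \emph{energy} $\en(\mu)$ is the maximum of $|x|^2$ on its support, with $\en(0)=0$. The boundary map is
$$\partial:\R[X]\to\R[Y],\qquad \partial[x]=\sum_{f\text{ arrow at }a}\pm[fx]\quad(x\in\Lambda_a).$$
It satisfies $\|\partial\mu\|\leq2|\mathcal E|\,\|\mu\|$ and $\en(\partial\mu)\leq\en(\mu)$. A measure $\mu$ is \emph{balanced} if $\partial\mu=0$. This means that for each edge $e$ from $a$ to $b$, the image of $\mu|_{\Lambda_a}$ by $s_e$ equals the image of $\mu|_{\Lambda_b}$ by $t_e$.

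\medskip
We define the slices of $\mathcal S$. Let $N>0$ and $\tau$ be rational numbers. For $z\in\mathcal A\sqcup\mathcal E$ and $m\in L_z^\vee$ with $|m|^2=N$, put
$$\Lambda_z(m,\tau)=\{x\in\Lambda_z\ |\ \langle m,x\rangle=\tau\}.$$
For $x$ in this set, the vector $x^\perp=x-(\tau/N)m$ is orthogonal to $m$, and
\begin{equation}\label{eq pyth}
|x|^2=\tau^2/N+|x^\perp|^2.
\end{equation}
If $\Lambda_z(m,\tau)$ is not empty, the map $x\mapsto x^\perp$ identifies it with an affine lattice in the Euclidean space $m^\perp$.

The \emph{slice} $\mathcal S(N,\tau)$ is the following system. Its vertices (resp. edges) are the pairs $(z,m)$ with $z\in\mathcal A$ (resp. $z\in\mathcal E$), $m\in L_z^\vee$, $|m|^2=N$ and $\Lambda_z(m,\tau)\neq\emptyset$. They carry the affine lattices just described. If $e$ goes from $a$ to $b$, then $(e,m)$ goes from $(a,s_e^*m)$ to $(b,t_e^*m)$, and its arrows are the restrictions of $s_e$ and $t_e$.

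These restrictions are projections. Indeed, for an arrow $f:V_a\to V_e$ we have
\begin{equation}\label{eq fibre}
\Lambda_a(f^*m,\tau)=\Lambda_a\cap f^{-1}\Lambda_e(m,\tau),
\end{equation}
so this set maps onto $\Lambda_e(m,\tau)$. Moreover $f(x^\perp)=(fx)^\perp$, and $f^*$ maps $m^\perp$ isometrically into $(f^*m)^\perp$.

Let $X',Y',\partial'$ denote the objects attached to $\mathcal S(N,\tau)$. A point of $X'$ or $Y'$ is a pair $(m,x)$ with $x\in\Lambda_z(m,\tau)$. Forgetting $m$ gives maps $X'\to X$ and $Y'\to Y$ with finite fibres. Let $j$ be the direct image of measures under these maps, and let $r$ be the inverse image, $(r\mu)(m,x)=\mu(x)$.

\begin{lemma}\label{lem slice}
Assume that $\mathcal S$ has dimension $\leq n$, with $n\geq1$.

{\rm (i)} The slices have dimension $\leq n-1$. For fixed $N$, only finitely many systems arise as $\mathcal S(N,\tau)$.

{\rm (ii)} We have $\partial'r=r\partial$.

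{\rm (iii)} For $x\in\Lambda_a(m,\tau)$ we have $(\partial j-j\partial')[m,x]=\sum\pm[fx]$, where the sum is over the arrows $f:V_a\to V_e$ at $a$ such that $m\notin f^*V_e$.
\end{lemma}

\begin{proof}
(i) The assertion on the dimension is clear. There are finitely many pairs $(z,m)$ with $|m|^2=N$. Choose an integer $D>0$ such that $Dm\in L_z$ and $D\langle m,\Lambda_z\rangle\subset\Z$ for all of them. The slice is empty unless $D\tau\in\Z$. We have $\Lambda_z(m,\tau+DN)=\Lambda_z(m,\tau)+Dm$, hence $\mathcal S(N,\tau+DN)=\mathcal S(N,\tau)$. As $N$ is rational, this leaves finitely many systems.

(ii) By \eqref{eq fibre}, an arrow has the same fibre over a point of $\Lambda_e(m,\tau)$ in $\mathcal S$ as in the slice.

(iii) By \eqref{eq proj}, the arrows of the slice at $(a,m)$ are exactly the restrictions of the arrows $f$ at $a$ with $m\in f^*V_e$.
\end{proof}

\section{Balanced measures}\label{S balanced}

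We write $\varphi_n(\rho)=(\log(\rho+3))^n$ for $\rho\geq0$. This is $\geq1$, and it is non-decreasing in $\rho$ and in $n$.

\begin{proposition}\label{prop key}{\rm [Key result]}
Let $\mathcal S$ be a system of dimension $\leq n$.

{\rm (i)} Every finite subset of $X$ is contained in the support of a balanced measure $\beta\in\R[X]$ with values in $\Z_{\geq0}$.

{\rm (ii)} There is a constant $C$ with the following property. For $\rho\geq0$ and $d\in\Img\partial$ with $\en(d)\leq\rho$, there exists $\mu\in\R[X]$ such that
$$\mu\geq0,\qquad\partial\mu=d,\qquad\en(\mu)\leq\rho+C,\qquad\|\mu\|\leq e^{C\varphi_n(\rho)}\|d\|.$$
\end{proposition}

Only (i) is used later. Part (ii) makes the induction on $n$ possible.

If $n=0$, each affine lattice is a point and $\beta=\sum_{x\in X}[x]$ is balanced. For (ii), apply to $d$ a fixed linear section of $\partial$ and add $B\|d\|\beta$ for a large constant $B$.

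In the rest of this section we assume that $n\geq1$ and that the proposition holds in dimension $\leq n-1$. All constants depend only on $\mathcal S$.

\begin{lemma}\label{lem shell}
There exist $\theta\in(0,1)$, $\rho_0\geq1$ and $C_1>0$ with the following property. For $\rho\geq\rho_0$ and $d\in\Img\partial$ with $\en(d)\leq\rho$, there exists $\mu\geq0$ in $\R[X]$ such that
$$\en(\mu)\leq\rho+C_1,\qquad\en(d-\partial\mu)\leq\theta\rho,\qquad\|\mu\|+\|d-\partial\mu\|\leq e^{C_1\varphi_{n-1}(\rho)}\|d\|.$$
\end{lemma}

\begin{proof}
\emph{Step 1: the constants.} Choose $c\in(0,1]$ such that every non-zero vector of every $L_z^\vee$ has length $\geq c$, and such that
\begin{equation}\label{eq c}
\dist(m,f^*V_e)\geq c\quad\text{for every arrow }f:V_a\to V_e\text{ and every }m\in L_a^\vee\setminus f^*V_e.
\end{equation}
This is possible because the image of $L_a^\vee$ in $V_a/f^*V_e$ is a lattice.

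There is $Q\geq1$ such that, for every edge $e$ and every non-zero $y\in V_e$, one can find a non-zero $m\in L_e^\vee$ with
\begin{equation}\label{eq mink}
|m|\leq Q,\qquad\langle m,y\rangle\geq0,\qquad\dist(m,\R y)\leq c/10.
\end{equation}
To see this, apply Minkowski's theorem to a long cylinder of radius $c/10$, with axis $\R y$ and centre $0$. Its volume does not depend on $y$.

Let $\mathcal N$ be the finite set of the numbers $|m|^2$, where $m$ is a non-zero vector of length $\leq Q$ in some $L_e^\vee$. We have $c^2\leq N\leq Q^2$ for $N\in\mathcal N$. By Lemma~\ref{lem slice}(i) and the induction hypothesis, Prop.~\ref{prop key}(ii) holds for all the slices $\mathcal S(N,\tau)$ with $N\in\mathcal N$, with the function $\varphi_{n-1}$ and a single constant $C'>0$. Put
$$\theta=1-\frac{c^2}{100Q^2},\qquad\rho_0=\max\Big(1,\frac{50Q^2C'}{c^2}\Big).$$

\emph{Step 2: the outer slices.} Fix $\rho\geq\rho_0$. For $N\in\mathcal N$, put $u=u_N=c(\rho/N)^{1/2}$. Then
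\begin{equation}\label{eq u}
C'\leq u^2/50,\qquad\rho-u^2/100\leq\theta\rho,\qquad u^2\leq\rho.
\end{equation}
We say that $\tau$ is \emph{outer for $N$} if $\tau>0$ and $\rho-u^2/25\leq\tau^2/N\leq\rho$. Let $Y_N\subset Y$ be the union of the sets $\Lambda_e(m,\tau)$ with $|m|^2=N$ and $\tau$ outer for $N$.

Let $\tau$ be outer for $N$, let $|m|^2=N$, and let $x\in\Lambda_z(m,\tau)$ satisfy $|x|^2\leq\rho+C'$. By \eqref{eq pyth} and \eqref{eq u}, we have $|x^\perp|^2\leq u^2/25+u^2/50$ and $(c\tau/N)^2\geq24u^2/25$. Hence
\begin{equation}\label{eq outer}
|x^\perp|\leq u/4,\qquad c\tau/N\geq3u/4.
\end{equation}
We establish three properties.

\smallskip
(A) \emph{Every $y\in Y$ with $\theta\rho<|y|^2\leq\rho$ belongs to some $Y_N$.}
Take $m$ as in \eqref{eq mink}, and put $N=|m|^2$ and $\tau=\langle m,y\rangle$. Then
$$\rho\geq\frac{\tau^2}{N}=|y|^2-\frac{|y|^2\dist(m,\R y)^2}{N}\geq\theta\rho-\frac{u^2}{100}\geq\rho-\frac{u^2}{50}.$$
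So $\tau$ is outer for $N$.

\smallskip
(B) \emph{For fixed $N$, a point $y\in\Lambda_e$ with $|y|^2\leq\rho$ lies in $\Lambda_e(m,\tau)$ for at most one pair $(m,\tau)$ with $|m|^2=N$ and $\tau$ outer.}
Suppose that $(m,\tau)$ and $(m',\tau')$ are two distinct such pairs. Then $m\neq m'$, and $|\tau m-\tau'm'|/N\leq u/2$ by \eqref{eq outer}. On the other hand,
$$|\tau m-\tau'm'|^2=N(\tau-\tau')^2+\tau\tau'|m-m'|^2\geq c^2\tau\tau'\geq(3uN/4)^2.$$
This is a contradiction.

\smallskip
(C) \emph{Let $\tau$ be outer for $N=|m|^2$, and let $x\in\Lambda_a(m,\tau)$ satisfy $|x|^2\leq\rho+C'$. If $f:V_a\to V_e$ is an arrow with $m\notin f^*V_e$, then $|fx|^2\leq\theta\rho$.}
By \eqref{eq c} and \eqref{eq outer}, we have $\dist(x,f^*V_e)\geq c\tau/N-|x^\perp|\geq u/2$. Then \eqref{eq proj} and \eqref{eq u} give $|fx|^2\leq\rho+u^2/50-u^2/4\leq\theta\rho$.

\smallskip
\emph{Step 3: clearing $Y_N$.} Fix $N\in\mathcal N$, and let $d\in\Img\partial$ have energy $\leq\rho$. For $\tau$ outer, let $d_\tau=rd$ be the inverse image of $d$ on the slice $\mathcal S(N,\tau)$. Only finitely many $d_\tau$ are non-zero. By Lemma~\ref{lem slice}(ii), $d_\tau$ is a boundary in the slice. By \eqref{eq pyth}, its energy there is $\leq\rho-\tau^2/N$. So there is a measure $\mu_\tau\geq0$ on the slice with
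$$\partial'\mu_\tau=d_\tau,\qquad\en(\mu_\tau)\leq\rho-\tau^2/N+C',\qquad\|\mu_\tau\|\leq e^{C'\varphi_{n-1}(\rho)}\|d_\tau\|.$$
Put $\mu_N=\sum_\tau j\mu_\tau$. Then $\mu_N\geq0$ and $\en(\mu_N)\leq\rho+C'$.

By (B), the sum $\sum_\tau jd_\tau$ is the restriction of $d$ to $Y_N$, and $\sum_\tau\|d_\tau\|\leq\|d\|$. By (C) and Lemma~\ref{lem slice}(iii), the measure $\partial\mu_N-\sum_\tau jd_\tau$ has energy $\leq\theta\rho$. Therefore, at a point $y$ with $|y|^2>\theta\rho$,
$$(d-\partial\mu_N)(y)=\begin{cases}0&\text{if }y\in Y_N,\\ d(y)&\text{if }y\notin Y_N.\end{cases}$$
The measure $d-\partial\mu_N$ is again a boundary of energy $\leq\rho$, and
$$\|\mu_N\|+\|d-\partial\mu_N\|\leq\big(1+(1+2|\mathcal E|)e^{C'\varphi_{n-1}(\rho)}\big)\|d\|.$$

Perform this operation successively for all $N\in\mathcal N$, each time on the remaining boundary, and let $\mu$ be the sum of the measures obtained. By (A), we have $\en(d-\partial\mu)\leq\theta\rho$. As $\mathcal N$ does not depend on $\rho$, the other two estimates hold for a suitable $C_1\geq C'$.
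\end{proof}

Let $\mathcal D=\{d\in\Img\partial\ |\ \en(d)\leq\rho_0\}$. This is a finite dimensional vector space.

\begin{lemma}\label{lem core}
There is a constant $C_2$ with the following property. For $\rho\geq0$ and $d\in\Img\partial$ with $\en(d)\leq\rho$, there exists $\mu\geq0$ in $\R[X]$ such that
$$\en(\mu)\leq\rho+C_1,\qquad d-\partial\mu\in\mathcal D,\qquad\|\mu\|+\|d-\partial\mu\|\leq e^{C_2\varphi_n(\rho)}\|d\|.$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem shell} with $\rho,\theta\rho,\theta^2\rho,\dots$ as long as these numbers are $\geq\rho_0$, and add the measures obtained. There are $O(\log(\rho+3))$ steps. Each step multiplies $\|\mu\|+\|d-\partial\mu\|$ by at most $e^{C_1\varphi_{n-1}(\rho)}$.
\end{proof}

For $\sigma\geq1$, define a summable function on each $\Lambda_z$ by
$$g_\sigma(x)=\covol(L_z)\,\sigma^{-\dim V_z}\,e^{-\pi|x|^2/\sigma^2}.$$
(In this section $\pi$ is the real number.) Let $\gamma_\sigma\in\R[X]$ be the restriction of $g_\sigma$ to the set of $x\in X$ with $|x|\leq\sigma^2$.

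\begin{lemma}\label{lem gauss}
There is $\eta>0$ such that $\|\partial\gamma_\sigma\|=O(e^{-\eta\sigma^2})$.
\end{lemma}

\begin{proof}
Let $L$ be a lattice in a Euclidean space of dimension $k$, and let $w$ be any vector of that space. The Poisson formula gives
\begin{equation}\label{eq poisson}
\covol(L)\,\sigma^{-k}\sum_{x\in w+L}e^{-\pi|x|^2/\sigma^2}=\sum_{m\in L^\vee}e^{2\pi i\langle m,w\rangle}e^{-\pi\sigma^2|m|^2}=1+O(e^{-\eta\sigma^2}),
\end{equation}
uniformly in $w$, for some $\eta>0$ depending on $L$. We use it for finitely many lattices, and take a common $\eta\leq\pi/2$. In particular, the total mass of $g_\sigma$ on each $\Lambda_z$ is bounded independently of $\sigma$.

Let $f:V_a\to V_e$ be an arrow and put $L=L_a\cap\Ker f$. As $f(L_a)=L_e$, we have $\covol(L_a)=\covol(L)\covol(L_e)$. The fibre of $f$ over $y\in\Lambda_e$ has the form $f^*y+w+L$ with $w\in\Ker f$, and $f^*y$ is orthogonal to $\Ker f$. So \eqref{eq poisson} gives
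$$\sum_{x\in\Lambda_a,\ fx=y}g_\sigma(x)=g_\sigma(y)\big(1+O(e^{-\eta\sigma^2})\big),$$
uniformly in $y$. The main terms are the same for $s_e$ and for $t_e$. Hence the boundary of the summable measure $g_\sigma$ on $X$ has norm $O(e^{-\eta\sigma^2})$.

Finally, $g_\sigma(x)\leq2^{n/2}e^{-\pi\sigma^2/2}g_{\sigma\sqrt2}(x)$ when $|x|>\sigma^2$. So the truncation removes a mass $O(e^{-\pi\sigma^2/2})$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop key}]
As $\mathcal D$ is a finite dimensional subspace of $\Img\partial$, there are a finite set $S\subset X$ and a linear map $\lambda:\mathcal D\to\R[S]$ with $\partial\lambda=1$. We may enlarge $S$ to contain any given finite set.

(i) We have $\en(\partial\gamma_\sigma)\leq\sigma^4$. Lemma~\ref{lem core}, applied to $-\partial\gamma_\sigma$, gives $\mu_\sigma\geq0$ such that $d_\sigma=\partial(\gamma_\sigma+\mu_\sigma)$ lies in $\mathcal D$. By Lemma~\ref{lem gauss},
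$$\|d_\sigma\|=O\big(e^{C_2\varphi_n(\sigma^4)-\eta\sigma^2}\big)=o(\sigma^{-n})\qquad(\sigma\to\infty).$$
On the finite set $S$, the function $\sigma^n\gamma_\sigma$ is bounded below by a positive constant when $\sigma$ is large. Hence for large $\sigma$ the balanced measure
$$\gamma_\sigma+\mu_\sigma-\lambda(d_\sigma)$$
is $\geq0$ on $X$ and $>0$ on $S$. Let $S'$ be its support. The balanced measures in $\R[S']$ form a subspace defined over $\Q$, which meets the open positive orthant. This subspace therefore contains a measure $\beta$ with positive integer values on $S'$.

(ii) Take $\mu$ as in Lemma~\ref{lem core} and put $d_0=d-\partial\mu\in\mathcal D$. There is a constant $B$, independent of $d$, such that $\lambda(d_0)+B\|d_0\|\beta\geq0$. The measure $\mu+\lambda(d_0)+B\|d_0\|\beta$ has the required properties.
\end{proof}

\section{Periodic linear forms}\label{S periodic}

We prove Prop.~\ref{prop periodic}. Let $a_1,\dots,a_h$ be free generators of $\Phi$, and let $M$ satisfy the hypotheses of the proposition. For a subspace $W$ of $M$, we put $W_i=W\cap a_i^{-1}W$.

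\begin{lemma}\label{lem linear}
Every finite dimensional subspace of $M$ is contained in a finite dimensional subspace $W$ which generates $M$ and has the following property. If $\psi:W\to M'$ is a linear map to a $\Q[\Phi]$-module such that
$$\psi(a_iw)=a_i\psi(w)\qquad(1\leq i\leq h,\ w\in W_i),$$
then $\psi$ extends to a homomorphism $M\to M'$.
\end{lemma}

\begin{proof}
Choose generators $m_1,\dots,m_k$ of $M$ whose linear span contains the given subspace. Choose finitely many defining relations between them. Let $l$ be a bound for the word length of the elements of $\Phi$ appearing in these relations. Let $W$ be spanned by the $gm_j$ with $g$ of length $\leq l$.

By induction on the length, $\psi(gm_j)=g\psi(m_j)$ for all such $g$. Indeed, if the reduced word of $g$ is $a_ig'$ then $g'm_j\in W_i$, and if it is $a_i^{-1}g'$ then $gm_j\in W_i$. So the $\psi(m_j)$ satisfy the defining relations, and the resulting homomorphism agrees with $\psi$ on $W$.
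\end{proof}

Fix such a $W$. Define linear maps $s_i,t_i:W^*\to W_i^*$ between the dual spaces by
$$(s_ix)(w)=x(a_iw),\qquad(t_ix)(w)=x(w).$$

\begin{lemma}\label{lem system}
There are Euclidean structures and lattices on $W^*$ and on the $W_i^*$ for which all the $s_i$ and $t_i$ are projections.
\end{lemma}

\begin{proof}
Consider the quadratic forms $b$ on $\R\otimes W$ such that $b(a_iw)=b(w)$ for all $i$ and all $w\in W_i$. They form a vector space defined over $\Q$. It contains a positive definite form by hypothesis, hence a rational positive definite form. For that form the two maps $W_i\to W$, given by $w\mapsto a_iw$ and $w\mapsto w$, are isometric. We give $W^*$ and $W_i^*$ the dual forms. Then the adjoints of $s_i$ and $t_i$ are isometric.

Next we look for a lattice $\mathcal L\subset W$ such that
\begin{equation}\label{eq lattice}
W_i\cap\mathcal L=W_i\cap a_i^{-1}\mathcal L\qquad(1\leq i\leq h).
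\end{equation}
This condition can be checked after completion at each prime $\ell$. Start from any lattice in $W$. The two sides of \eqref{eq lattice} are then lattices in $W_i$, so they have the same completion at all but finitely many $\ell$. At each remaining prime $\ell$, replace the completion of the lattice by the unit ball of $\Q_\ell\otimes W$ for an invariant norm on $\Q_\ell\otimes M$. This unit ball is a $\Z_\ell$-lattice, and it satisfies the local form of \eqref{eq lattice} because the $a_i$ are isometries. The modified lattice $\mathcal L$ satisfies \eqref{eq lattice}.

Let $\mathcal L_i$ be the common value of the two sides of \eqref{eq lattice}. Both $\mathcal L_i=W_i\cap\mathcal L$ and $a_i\mathcal L_i=a_iW_i\cap\mathcal L$ are direct summands of $\mathcal L$. Hence $s_i$ and $t_i$ both map $\Hom(\mathcal L,\Z)$ onto $\Hom(\mathcal L_i,\Z)$.
\end{proof}

Let $\Omega$ be a finite set with a right action of $\Phi$. We let $\Phi$ act on $\Q^\Omega$ by $(gf)(\omega)=f(\omega g)$. A \emph{labelling} of $\Omega$ is a map $x:\Omega\to W^*$ such that
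\begin{equation}\label{eq label}
s_i\,x(\omega)=t_i\,x(\omega a_i)\qquad(\omega\in\Omega,\ 1\leq i\leq h).
\end{equation}
A labelling defines a linear map $\psi:W\to\Q^\Omega$ by $\psi(w)(\omega)=x(\omega)(w)$. Condition \eqref{eq label} says that $\psi(a_iw)=a_i\psi(w)$ for $w\in W_i$. By Lemma~\ref{lem linear}, $\psi$ extends to a homomorphism $M\to\Q^\Omega$.

\begin{lemma}\label{lem label}
For every $x_0\in W^*$ there are a finite transitive right $\Phi$-set $\Omega$, a point $\omega_0\in\Omega$ and a labelling $x$ with $x(\omega_0)=x_0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem system} gives a system with one vertex and $h$ loops. Labellings can be multiplied by rational numbers, so we may assume that $x_0$ lies in the lattice of $W^*$. By Prop.~\ref{prop key}(i), there is a balanced measure $\beta$ with values in $\Z_{\geq0}$ and with $\beta(x_0)>0$.

Take a finite set $\Omega$ and a map $x:\Omega\to W^*$ whose fibre over each $x'$ has $\beta(x')$ elements. Choose $\omega_0$ above $x_0$. As $\beta$ is balanced, the fibres of $s_i\circ x$ and of $t_i\circ x$ over any point of $W_i^*$ have the same cardinality. So there is a permutation $\omega\mapsto\omega a_i$ of $\Omega$ satisfying \eqref{eq label}. These permutations define an action of the free group $\Phi$. Replace $\Omega$ by the orbit of $\omega_0$.
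\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop periodic}]
Choose $W$ containing the given subspace, and extend the given form to $x_0\in W^*$. Compose the homomorphism $M\to\Q^\Omega$ provided by Lemma~\ref{lem label} with evaluation at $\omega_0$. The resulting form extends $x_0$, and it is invariant under the stabilizer of $\omega_0$, which has finite index.
\end{proof}

Since $x_0$ is arbitrary, we can also control the coinvariants $M_\Gamma$ in cyclic coverings.

\begin{proposition}\label{prop cyclic}
Assume moreover that $M$ is infinite dimensional. There are a subgroup $\Gamma_1$ of finite index in $\Phi$ and a surjective homomorphism $\kappa:\Gamma_1\to\Z$ such that $\dim_\Q M_{\Gamma_k}\geq k$ for all $k\geq1$, where $\Gamma_k=\kappa^{-1}(k\Z)$.
\end{proposition}

\begin{proof}
If $W_i=W$ for all $i$, then $W$ is $\Phi$-stable and $M=W$. So we may assume that $W_1\neq W$. Choose $x_0\neq0$ in $W^*$ with $t_1x_0=0$, and take $\Omega,\omega_0,x$ as in Lemma~\ref{lem label}.

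Let $\Phi$ act on $\Omega\times\Z$ by $(\omega,\nu)a_i=(\omega a_i,\nu)$, with one exception: $(\omega,\nu)a_1=(\omega_0,\nu+1)$ when $\omega a_1=\omega_0$. The stabilizer $\Gamma_1$ of $\omega_0$ acts on $\{\omega_0\}\times\Z$ by translations, through a homomorphism $\kappa$. If the $a_1$-cycle of $\omega_0$ has length $l$, then $\kappa(a_1^l)=1$. So $\kappa$ is surjective, and $\Omega_k=\Omega\times\Z/k\Z$ is a transitive $\Phi$-set in which $(\omega_0,0)$ has stabilizer $\Gamma_k$.

For $\nu\in\Z/k\Z$, define $x_\nu:\Omega_k\to W^*$ to be $x$ on $\Omega\times\{\nu\}$ and $0$ elsewhere. This is a labelling: at the exceptional moves both sides of \eqref{eq label} vanish, because $s_1x(\omega_0a_1^{-1})=t_1x_0=0$. The $k$ labellings $x_\nu$ are non-zero and have disjoint supports. They give $k$ linearly independent elements of
$$\Hom_\Phi(M,\Q^{\Omega_k})=\Hom(M_{\Gamma_k},\Q).\qedhere$$
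\end{proof}

\section{Discrete cocompact subgroups}\label{S discrete}

We return to the group $G$ and recall two classical results.

\begin{fact}\label{fact G}
{\rm a)} The group $G$ has discrete cocompact subgroups \cite{Lub}. Each of them acts on the Bruhat--Tits tree with finite stabilizers and finite quotient, hence contains a finitely generated free subgroup of finite index \cite[II.2.6]{Ser}.

{\rm b)} A subrepresentation of a finitely generated smooth complex representation of $G$ is finitely generated \cite[3.12]{Ber}.
\end{fact}

If $V$ is a model of $\pi$ over $E$, Frobenius reciprocity gives
\begin{equation}\label{eq mult}
m(\pi,\Gamma)=\dim_\CC\Hom_\Gamma(\pi,\CC)=[E:\Q]^{-1}\dim_\Q V_\Gamma.
\end{equation}

\begin{lemma}\label{lem fp}
Let $V$ be a model of $\pi$ over a number field $E$, and let $\Phi$ be a free discrete cocompact subgroup of $G$. Then $V$ is a finitely presented $\Q[\Phi]$-module.
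\end{lemma}

\begin{proof}
The representation $V$ is irreducible, hence a quotient of $E[G/K]$ for some open compact subgroup $K$. By Fact~\ref{fact G}~b), an increasing sequence of subrepresentations of $E[G/K]$ becomes stationary after extension of scalars to $\CC$, so it is stationary. The kernel of $E[G/K]\to V$ is therefore finitely generated, and there is an exact sequence
$$E[G/K']^k\to E[G/K]\to V\to0$$
with $K'$ open compact. The group $\Phi$ is discrete, torsion free and cocompact, so it acts freely with finitely many orbits on $G/K$ and on $G/K'$. The first two terms are thus free $\Q[\Phi]$-modules of finite rank.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm main}]
a)~$\Rightarrow$~b). Assume that $m(\pi,\Gamma)\neq0$, and choose an open compact subgroup $K$ with $\pi^K\neq0$. The Hecke algebra $\Q[K\backslash G/K]$ acts on $C^\infty(\Gamma\backslash G,\Q)^K$ through a finite dimensional quotient. Let $E\subset\CC$ be any number field which splits this quotient. The simple module $\pi^K$ is then defined over $E$. As $\Hom$ commutes with extension of scalars, there is a Hecke submodule $U\subset C^\infty(\Gamma\backslash G,E)^K$ with $\CC\otimes_EU\simeq\pi^K$.

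Let $V$ be the $E[G]$-submodule generated by $U$. The representation $C^\infty(\Gamma\backslash G,\CC)$ is admissible and unitary, hence semi-simple. Its subrepresentation $\CC\otimes_EV$ is generated by its $K$-invariants, and these form the simple module $\CC\otimes_EU$. So $\CC\otimes_EV$ is irreducible, and it is isomorphic to $\pi$.

For each place $v$, the space $E_v\otimes_EV$ embeds in $C^\infty(\Gamma\backslash G,E_v)$. It inherits the supremum norm when $v$ is finite, and the $L^2$-norm when $v$ is infinite.

b)~$\Rightarrow$~c). Let $V$ be a model over $E$ as in b). Let $\Phi$ be a free subgroup of finite index in the given discrete cocompact subgroup. We have
$$\R\otimes_\Q V=\bigoplus_{v|\infty}E_v\otimes_EV,\qquad\Q_\ell\otimes_\Q V=\bigoplus_{v|\ell}E_v\otimes_EV.$$
Together with Lemma~\ref{lem fp}, this shows that $M=V$ satisfies the hypotheses of Prop.~\ref{prop periodic}. So $V$ has a non-zero periodic linear form. Its stabilizer $\Gamma$ has finite index in $\Phi$, and $m(\pi,\Gamma)\neq0$ by \eqref{eq mult}.

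c)~$\Rightarrow$~a) follows from Fact~\ref{fact G}~a).
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm mult}]
Take $V$ and $\Phi$ as above and apply Prop.~\ref{prop cyclic}. By \eqref{eq mult}, we get $m(\pi,\Gamma_k)\geq k/[E:\Q]$.
\end{proof}

At a place above $p$, the unit ball of an invariant norm need not have admissible reduction. Under condition b) the norms can be improved, by the argument of \cite[\S6]{V2}.

\begin{corollary}
Let $V$ be a model over $E$ which is integral at all finite places and unitary at all infinite places. Then $V$ is spanned by a $G$-stable $O_E$-submodule $L$ such that $L^K$ is finitely generated for every open compact subgroup $K$, and $L/\mathfrak pL$ is admissible for every maximal ideal $\mathfrak p$ of $O_E$.
\end{corollary}

\begin{proof}
We have $V_\Gamma\neq0$ for some $\Gamma$, so $V$ embeds in $C^\infty(\Gamma\backslash G,E)$. Take $L=V\cap C^\infty(\Gamma\backslash G,O_E)$. The quotient $C^\infty(\Gamma\backslash G,O_E)/L$ is torsion free, so $L/\mathfrak pL$ embeds in the admissible representation $C^\infty(\Gamma\backslash G,O_E/\mathfrak p)$.
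\end{proof}

\section{The group $PGL(2,F)$}\label{S PGL2}

In this section $G=PGL(2,F)$. We deduce Cor.~\ref{cor PGL2} from Thm.~\ref{thm main}.

An irreducible smooth representation of $G$ is a character, a twist of the Steinberg representation by a character, a supercuspidal representation, or an irreducible $I(\chi)$ \cite{BH}. The first three kinds satisfy condition b):

-- The characters of $G$ have order $\leq2$.

-- The Steinberg representation is unitary. Its model $C^\infty(\mathbb P^1(F),\Q)/\Q$ carries the quotients of the supremum norms.

-- A supercuspidal representation is compactly induced from a representation, with finite image, of an open compact subgroup \cite[\S15]{BH}. The inducing representation has a model over a number field with invariant norms at all places, and compact induction preserves this.

\medskip
It remains to treat the irreducible $I(\chi)$. Recall that $\alpha=q^{1/2}\chi(\varpi)$. We attach to $\chi$ an open compact subgroup $J$, a character $\varepsilon$ of $J$ and a number $t$, as follows.

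-- If $\chi^2$ is unramified, then $J=PGL(2,O_F)$, $\varepsilon=\chi\circ\det$ and $t=\alpha+q/\alpha$. In this case $I(\chi)$ is irreducible if and only if $t\neq\pm(q+1)$.

-- If $\chi^2$ has conductor $\varpi^l$ with $l\geq1$, then $J$ is the image of the group of matrices $g=(g_{ij})\in GL(2,O_F)$ with $g_{21}\in\varpi^lO_F$. We put $\varepsilon(g)=\chi(\det g)\chi(g_{22})^{-2}$ and $t=\alpha$. In this case $I(\chi)$ is always irreducible.

Let $P=\ind_J^G\varepsilon$ (compact induction). The algebra $\mathcal H=\End_GP$ has a standard basis indexed by the double cosets which intertwine $\varepsilon$. Each of these double cosets contains a power of $\operatorname{diag}(\varpi,1)$, where the basis element takes the value $1$.

\begin{fact}\label{fact PGL2}
{\rm a)} If $\chi^2$ is unramified, then $\mathcal H=\CC[T]$ for a standard basis element $T$, and the standard basis is contained in $\Z[T]$. If $\chi^2$ is ramified, the standard basis is $\{1,T^k,T'^k\ (k\geq1)\}$, with $TT'=T'T=q$. In both cases, if $I(\chi)$ is irreducible, then $I(\chi)\simeq P/(T-t)P$. {\rm (See \cite{Bor}, \cite{BL} for the first case and \cite{BK1}, \cite{BK2} for the second.)}

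{\rm b)} An irreducible $I(\chi)$ is unitary if and only if $\chi$ is unitary or $\chi=\chi_0|\cdot|^s$ with $\chi_0^2=1$ and $-1/2<s<1/2$ \cite[Thm.~4.6.7]{Bum}. Equivalently, $|t|=q^{1/2}$ if $\chi^2$ is ramified, and $t\in(-q-1,q+1)$ if $\chi^2$ is unramified.
\end{fact}

If $I(\chi)$ has a model over a number field, then $t$ is algebraic, since it is an eigenvalue of $T$ on a finite dimensional space defined over a number field. Assume from now on that $t$ is algebraic, and let $E$ be a number field containing $t$ and the values of $\varepsilon$. For an extension $k$ of $E$, let $P_k$ and $\mathcal H_k$ denote the objects above with coefficients in $k$. Then
$$V=P_E/(T-t)P_E$$
is a model of $I(\chi)$. It is absolutely irreducible. It is the only model over $E$ up to isomorphism, because $\Hom_G(V,-)$ commutes with extension of scalars.

The next lemma is due to Vign\'eras for tame $\chi$ \cite{V1}; other cases are in \cite{BB}, \cite{KdS}, \cite{CEGGPS}. We need it for every $\chi$ and every $F$, so we include a proof. It uses the completed Hecke algebra of \cite{ST}.

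\begin{lemma}\label{lem integral}
The model $V$ is integral at a finite place $v$ if and only if $|t|_v\leq1$ and, when $\chi^2$ is ramified, $|q/t|_v\leq1$.
\end{lemma}

\begin{proof}
Put $k=E_v$, and let $\xi:\mathcal H_k\to k$ be the character with $\xi(T)=t$. The condition of the lemma says that $|\xi|_v\leq1$ on the standard basis. It is necessary, because a standard basis element acts on $\varepsilon$-isotypic vectors as a finite sum of elements of $G$ multiplied by roots of unity.

Assume the condition. Let $B$ be the completion of $P_k$ for the supremum norm. A continuous $G$-endomorphism of $B$ is determined by the image of the canonical generator, and this image is a bi-equivariant function tending to $0$ at infinity. So the algebra of these endomorphisms is the completion of $\mathcal H_k$, with the standard basis as an orthonormal basis. The character $\xi$ extends to it by continuity. Hence $T-t$ has no continuous inverse on $B$.

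Let $\Phi$ be a free discrete cocompact subgroup of $G$. Let $R$ be the Banach convolution algebra of the functions $\Phi\to k$ tending to $0$ at infinity. Then $B\simeq R^N$ for some $N$, and $T-t$ lies in the Banach algebra $\End_R(B)$.

The algebra $R$ embeds in the product of the group algebras of the finite quotients of $\Phi$. Indeed, a non-zero element of $R$ attains its largest absolute value on a finite subset of $\Phi$, and it survives in any finite quotient of $\Phi$ into which this subset injects. So $\End_R(B)$ embeds in a product of finite dimensional algebras, and its right invertible elements are invertible.

Suppose that $(T-t)B$ is dense in $B$. Approximating a basis of $R^N$, we find $A\in\End_R(B)$ with $\|(T-t)A-1\|<1$. Then $T-t$ is right invertible, hence invertible, which is a contradiction.

So the quotient of $B$ by the closure of $(T-t)B$ is non-zero. Its norm induces a non-zero $G$-invariant seminorm on $k\otimes_EV$. This seminorm is a norm, because $k\otimes_EV$ is irreducible.
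\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor PGL2}]
In the proof of a)~$\Rightarrow$~b), the number field can be taken as large as we wish. So by Thm.~\ref{thm main}, an irreducible $I(\chi)$ occurs if and only if $t$ is algebraic and, for some $E$ as above, the model $V$ is integral at all finite places and unitary at all infinite places.

For an embedding $\iota:E\to\CC$, the representation $\CC\otimes_{\iota}V$ is the irreducible principal series with data $(\iota\circ\varepsilon,\iota(t))$. By Fact~\ref{fact PGL2}~b), unitarity at all infinite places is the condition on the conjugates of $t$ stated in the corollary. In the ramified case this condition makes $q/t$ a conjugate of $t$. So, once it holds, Lemma~\ref{lem integral} shows that $V$ is integral at all finite places exactly when $t$ is an algebraic integer.
\end{proof}

\end{document}
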